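# Flow-invariant Kähler structures on punctured cotangent bundles of Zoll manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Furutani constructed a Kähler structure on the punctured cotangent bundle of the Cayley plane that is invariant under the geodesic flow, and identified it with the cone $\{A\circ A=0,\ A\neq0\}$ in the complex exceptional Jordan algebra. We prove a converse with no symmetry assumption. For every Zoll metric of Cayley type, every flow-invariant Kähler structure is biholomorphic to a domain in this cone, and one exists exactly when the geodesic flow is symplectically conjugate to the standard flow. The analogous statement holds for every simply connected rank one type. It follows that Zoll manifolds of these types with entire Grauert tubes are symmetric spaces.

## 1. Results

Throughout, $M$ is a closed simply connected Riemannian manifold of dimension $n\ge3$. It is *Zoll* if all unit speed geodesics are periodic with the same least period, which we normalize to 1. It has *type* $M_0$ if its integral cohomology ring is that of the compact rank one symmetric space $M_0$:
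$$H^*(M)=\mathbb Z[v]/(v^{m+1}),\qquad \deg v=a,\qquad n=am.$$
This is the conclusion of the Bott–Samelson theorem [Be, Ch. 7], and it holds in particular when the geodesics are simple.

On $T_0^*M=T^*M\setminus M$, let $\omega$ be the canonical symplectic form and let $r=|p|$. The *geodesic flow* means the Hamiltonian flow of $r$, a free circle action. A complex structure on $T_0^*M$ is *admissible* if it is invariant under this flow and has $\omega$ as a Kähler form.

Each model $M_0$, scaled to have period 1, has an associated homogeneous variety $X_0$.

| $M_0$ | $(a,m)$ | $X_0$ |
|---|---|---|
| $S^n$ | $(n,1)$ | the quadric $Q^{n-1}$ |
| $\mathbb{CP}^m$, $m\ge2$ | $(2,m)$ | a smooth $(1,1)$ divisor in $\mathbb P^m\times\mathbb P^m$ |
| $\mathbb{HP}^m$, $m\ge2$ | $(4,m)$ | the symplectic Grassmannian $IG(2,2m+2)$ |
| $\mathbb{OP}^2$ | $(8,2)$ | $F_4/P_4$ |

Let $\mathbb E$ be the affine cone over $(X_0,\mathcal O(1))$ without its vertex. For $\mathbb{OP}^2$ this is Furutani's cone.

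### Previously known results

For the symmetric metrics, admissible structures with $T_0^*M_0\cong\mathbb E$ were constructed by Rawnsley [Ra] for spheres, by Furutani–Tanaka [FT] for complex and quaternionic projective spaces, and by Furutani [F] for the Cayley plane. Szőke [Sz] obtained such structures from adapted complex structures.

Mykytyuk [My] classified the structures that are also invariant under the transitive isometry group. González-Dávila [GD] treated the homogeneous Sasakian problem. These classifications require both the symmetric metric and group invariance.

A related question asks whether a Zoll manifold is symmetric when its *Grauert tube is entire*, that is, when its adapted complex structure exists on all of $TM$. This was proved for spheres by Burns–Leung [BL], for type $\mathbb{CP}^m$ by Li–Song [LS], and for type $\mathbb{HP}^2$ by Song [S1]. In September 2026, Song [S2] proved it for all types under the stronger hypothesis that $M$ is Blaschke. The announced proof of the Blaschke conjecture [O] also concerns that stronger hypothesis.

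### New results

**Theorem A.** *Let $M$ be a Zoll manifold of type $M_0$.*

1. *$T_0^*M$ has an admissible complex structure if and only if there is a diffeomorphism $T_0^*M\to T_0^*M_0$ preserving the Liouville form and $r$. Such a map conjugates the geodesic flows.*
2. *For every admissible $J$, there is a holomorphic open embedding $(T_0^*M,J)\to\mathbb E$ taking the geodesic flow to multiplication by $e^{2\pi it}$. If $J$ is invariant under fibre dilations, as Furutani's structure is, the embedding is onto.*

Let $\Sigma=\{r=1\}$. The manifold of oriented geodesics $X=\Sigma/S^1$ carries the reduced symplectic form $\omega_X$, with integral class $h$. Theorem A rests on the following result.

**Theorem B.** *If $\omega_X$ is Kähler for some complex structure on $X$, then $(X,h)\cong(X_0,c_1\mathcal O(1))$ as polarized complex manifolds.*

**Theorem C.** *A Zoll manifold of type $M_0$ with an entire Grauert tube is isometric to $M_0$.*

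The sphere and complex cases of Theorem B follow quickly from classifications of Fano manifolds, in the spirit of [BL, LS]. The substance is in the quaternionic and Cayley cases. Theorem C is new for $\mathbb{OP}^2$ and for $\mathbb{HP}^m$ with $m\ge3$.

In §3 we extract from the loop space a class $\varphi$ of norm 2 in a positive definite lattice. In §4 we show that the lines through a point of $X$ sweep out the class $\pm h\varphi$. In §5 we show that this determines $X$.

We use standard Morse theory of loop spaces, compactness and transversality for pseudoholomorphic curves, and deformation theory of rational curves. Other cited results are stated where they are used. Cohomology is integral unless indicated otherwise.

## 2. Preliminaries

### The loop space

Let $\Lambda$ be the space of $H^1$ loops $\mathbb R/\mathbb Z\to M$. Put $\mathcal E(\gamma)=(\int|\dot\gamma|^2)^{1/2}$ and $\Lambda^c=\{\mathcal E<c\}$. The constant loops $M$ are an equivariant strong deformation retract of $\Lambda^1$. At each positive integer level, the critical set is a nondegenerate copy of $\Sigma$.

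All normal Jacobi fields are periodic. Hence the index $k$ of a prime geodesic is its number of conjugate points in $(0,1)$, and the $j$-th iterate has index $jk+(j-1)(n-1)$. This exceeds $k+1$ for $j\geq2$. So the first nonzero homology of $(\Lambda,M)$ is in degree $k$, and it is generated by a descending disc at a prime geodesic. Since $\pi_j(\Lambda,M)=\pi_{j+1}(M)$, we get $k=a-1$.

### The symplectic cut

Write the Liouville form as $r\theta$, and let $R$ generate the geodesic flow. Then $\theta(R)=1$, and $d\theta$ is the pullback of $\omega_X$.

As in [Au], collapse the circles in the boundary of $D^*M=\{r\le1\}$. The result is a closed symplectic manifold $Y$ containing $M$ as a Lagrangian and $X$ as a symplectic divisor. Both $X$ and $Y$ are simply connected.

There is a disc bundle $\Pi:Y\setminus M\to X$. The fibre over $\gamma$ closes up to a disc $D_\gamma$ of area 1 with boundary on the geodesic $\gamma$. It generates $\pi_2(Y,M)=H_2(Y,M)=\mathbb Z$. Thus area equals intersection number with $X$. We also write $h$ for the Poincaré dual of $X$ in $Y$.

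The Maslov index of $D_\gamma$ is $n+a$. Indeed, its tangent bundle contributes 2. Its normal bundle is trivialized by $d\Pi$, with values in the space $T_\gamma X$ of normal Jacobi fields. The boundary condition is transverse, hence homotopic, to the loop of Lagrangians $\{\text{Jacobi fields vanishing at }t\}$. This loop contributes the number $k+n-1$ of conjugate points in $(0,1]$.

So $M$ is monotone with minimal Maslov number $n+a$, and adjunction gives
$$c_1(X)=\iota h,\qquad \iota=\frac{n+a-2}{2}.\tag{1}$$

**Until the end of §5, assume that $\omega_X$ is Kähler.** Then $X$ is a Fano manifold of dimension $n-1$. Let $L$ be the line bundle with $c_1(L)=h$.

### Theorem B for spheres and complex projective spaces

If $m=1$, then $-K_X=(\dim X)L$. The Kobayashi–Ochiai theorem [KO] gives $(X,L)=(Q^{n-1},\mathcal O(1))$.

If $a=2$, then $\dim X=2m-1$. The Gysin sequence shows that $b_2(X)=2$ and that $h$ is primitive, so $X$ has index $m$. By Wiśniewski [Wi], such a Fano manifold is $X_0$, or $\mathbb P^{m-1}\times Q^m$, or the blow-up of $\mathbb P^{2m-1}$ along $\mathbb P^{m-2}$.

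In the last two cases, $H^*(X)/(h)$ is respectively $H^*(Q^m)/(y^m)$ or $\mathbb Z[y]/(y^{m+1},2y^m)$, where $y$ is the hyperplane class. The Gysin sequence would then give $H^n(\Sigma)=\mathbb Z/2$. But $H^n(\Sigma)=\mathbb Z/\chi(M)=\mathbb Z/(m+1)$. Hence $X=X_0$.

**From now until the end of §5, $a\in\{4,8\}$ and $m\ge2$.**

## 3. A class of norm two

A *handle* consists of a rank $k$ vector bundle $E\to X$ and an $S^1$-equivariant map
$$\Phi:\Sigma\times_XD(E)\to\Lambda$$
with the following properties:

- On the zero section, $\Phi$ is the inclusion of the prime geodesics.
- It is smooth near the zero section, and the Hessian of $\mathcal E\circ\Phi$ is negative definite on $E$.
- It maps the complement of the zero section into $\Lambda^1$, and the boundary into $M$.

Handles exist by equivariant Morse theory. This section applies to any handle, and a particular one is chosen in §4.

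Let $N\to X$ be the plane bundle whose circle bundle is $\Sigma$. Collapsing the boundary circles of the handle gives the $S^a$-bundle
$$\rho:B=S(E\oplus N)\to X.$$
Evaluation of loops at time zero descends to a map $G:B\to M$. On $\Sigma=S(N)\subset B$, it is the footpoint projection. A descending disc generates $H_k(\Lambda,M)\cong\pi_a(M)$, so $\alpha=G^*v$ has integral 1 on the suitably oriented fibres of $\rho$. Define
$$\varphi=\rho_*(\alpha^m)\in H^{n-a}(X).$$

Put $e=h^{a/2}$. Define polynomials in two variables $f,g$ by
$$P_{-1}=0,\qquad P_0=1,\qquad P_{j+1}=fP_j-gP_{j-1}.$$

**Proposition 1.**

1. *$H^2(X)=\mathbb Zh$, and $H^4(X)=\mathbb Zh^2$ if $a=8$. Multiplication by $h$ is an isomorphism $H^{n-a}(X)\to H^{n-a+2}(X)$.*
2. *The form $(z,z')=\int_Xzz'h^{a-1}$ on $H^{n-a}(X)$ is positive definite and even, and $(\varphi,\varphi)=2$.*
3. *There are $f\in H^a(X)$, $g\in H^{2a}(X)$ and an integer $\lambda\equiv2\pmod4$ such that*
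$$4g=f^2-\lambda ef+e^2,\qquad \varphi=P_{m-1},\qquad P_m=g\varphi=f\varphi^2=0.$$

*Proof.* **Additive structure.** Let $U\in H^n(Y)$ be dual to $M$, oriented by $v^m$. Since $4\mid n$, we have $U|_M=\chi(M)v^m=(m+1)v^m$. The Thom isomorphisms are
$$H^j(Y,X)=U\cdot H^{j-n}(M),\qquad H^j(Y,M)=H^{j-2}(X).$$
The first shows that $H^j(Y)\cong H^j(X)$ for $j\le n-1$. The second then shows by induction that, for $j\le n$, the monomials of degree $j$ in $h$ and $s$ form a basis of $H^j(Y)$. Here $s\in H^a(Y)$ is any lift of $v$. This proves (1). By duality, $H^*(X)$ is torsion free and concentrated in even degrees. The same then holds for $Y$ and $B$.

The primitive cohomology of $X$ has rank one in the degrees $0,a,\dots,n-a$ and vanishes otherwise. Each piece therefore has type $(j,j)$ with $j$ even. The Hodge–Riemann relations give the positive definiteness in (2).

**Relations on $X$.** The ring $H^*(B)$ is free over $H^*(X)$ on $1,\alpha$. The vertical Euler class has fibre integral 2, so it equals $2\alpha-f$ for some $f\in H^a(X)$. Its square is the Pontryagin class $p_{a/2}(E\oplus N)=h^2p_{a/2-1}(E)$. Hence
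$$\alpha^2-f\alpha+g=0,\qquad 4g=f^2-h^2p_{a/2-1}(E).\tag{2}$$
It follows that $\alpha^{j+1}=P_j\alpha-gP_{j-1}$. Since $\alpha^{m+1}=0$, we get $\varphi=P_{m-1}$ and $P_m=g\varphi=0$. Also $f\varphi^2=\varphi(P_m+gP_{m-2})=0$.

**Extension to $Y$.** The classes $f$ and $p_{a/2-1}(E)$ extend uniquely to $Y$. Along $\Sigma\subset B$, the vertical tangent bundle has the nowhere zero section $R$. Thus $2\alpha-f$ vanishes on $\Sigma$, and $f|_M=2v$. We may choose $s$ so that $f=2s+ce$ with $c\in\{0,1\}$.

Extend $g$ rationally to $Y$ by the second formula in (2), and extend $\varphi$ as $P_{m-1}$. For some rational numbers $\lambda,\mu$,
$$4g=f^2-\lambda ef-\mu e^2=4s^2+(4c-2\lambda)es+(c-\lambda c-\mu)e^2.\tag{3}$$
On $M$ we have $h=0$, so $g|_M=v^2$ and $P_j|_M=(j+1)v^j$.

Consider $\widehat B=B\cup_\Sigma D^*M$. It maps to $Y=X\cup_\Sigma D^*M$. The map $G$ extends to $\widehat B$ by the footpoint projection, so $\alpha$ extends with $\alpha^{m+1}=0$.

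As $B$ and $X$ have no odd cohomology, the group $H^*(\widehat B,B)=H^*(Y,X)$ injects into both $H^*(\widehat B)$ and $H^*(Y)$. Consequently $H^*(Y)\to H^*(\widehat B)$ is injective, with torsion-free cokernel $H^*(B)/H^*(X)$.

The class $\alpha^2-f\alpha+g$ on $\widehat B$ has degree $2a\le n$ and vanishes on $B$. It is therefore a multiple of $U$. It also vanishes on $M$, so it is zero. In particular, $g$ is integral on $Y$.

Likewise, $P_m$ vanishes on $X$ and restricts to $(m+1)v^m$ on $M$, so $P_m=U$. The identity $0=\alpha^{m+1}=P_m\alpha-g\varphi$ on $\widehat B$ now gives $g\varphi=U\cdot v$ on $Y$. Using $f\varphi=U+gP_{m-2}$, we compute
$$\int_Yf^2\varphi^2=2m+2(m-1),\qquad \int_Y4g\varphi^2=4m.$$
Subtract, and use (3) and the relation $f\varphi^2=0$ on $X$. The result is
$$\mu\,(\varphi,\varphi)=-2.\tag{4}$$

**Integrality.** Since $g$ is integral, (3) shows that $\lambda$ is an even integer and that $\mu$ is an integer congruent to $c(1-\lambda)$ modulo 4. By (4), $c=0$ is impossible. So $c=1$ and $\mu$ is odd. Positivity and (4) give $\mu=-1$ and $(\varphi,\varphi)=2$. Hence $\lambda\equiv2\pmod 4$.

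It remains to prove evenness. Give $f,g$ weights $1,2$. The ring $\mathbb Q[f,g]/(P_m,P_{m+1})$ is the rational cohomology of $Gr(2,m+1)$, so it vanishes in weight $2m-1$. Modulo 2, we have $e\equiv f$, and (3) expresses $s^2$ as a polynomial in $f,g$. For each basis element $z=s^je^{m-1-j}$, the class $z^2e$ is thus congruent to a polynomial of weight $2m-1$ in $f,g$. That polynomial vanishes on $X$, so $(z,z)$ is even. ∎

## 4. The class swept out by lines

A *line* in $X$ is a rational curve of $L$-degree one. For general $x\in X$, all lines through $x$ are free. The lines with a marked point mapping to $x$ form a smooth projective scheme $K_x$, a priori possibly empty, of pure dimension $d=\iota-2$.

Let $\pi:\mathcal U_x\to K_x$ be the universal $\mathbb P^1$-bundle, with evaluation map $\mathrm{ev}:\mathcal U_x\to X$. Let $F\in H^{n-a+2}(X)$ be dual to $\mathrm{ev}_*[\mathcal U_x]$.

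**Proposition 2.** *For a suitable handle, $F=\pm h\varphi$.*

We express $F$ as a count of discs and then compute that count in the loop space. The comparison of area with boundary length is modelled on Abbondandolo–Schwarz [AS] and Cieliebak–Latschev [CL]. A *disc* will mean a pseudoholomorphic map $(D,\partial D)\to(Y,M)$ of area 1. This is the minimal area, so discs are simple [La] and are regular for generic almost complex structures.

### Step 1. From lines to discs

We use the following results of Biran–Cornea [BC, §2.2 and Appendix A]. A closed oriented spin monotone Lagrangian $M\subset Y$ has a quantum homology $QH_*(M)$. It is computed by a deformation of the Morse complex over $\mathbb Q[t^{\pm1}]$, where $-\deg t$ is the minimal Maslov number. It is a module over $QH_*(Y)$, and the quantum inclusion $QH_*(M)\to QH_*(Y)$ is a module homomorphism.

Our $M$ is spin, and its minimal Maslov number is $n+a>n+2$. For degree reasons, $QH_*(M)=H_*(M;\mathbb Q)[t^{\pm1}]$ and $QH_{-2}(M)=0$. The quantum inclusion of a point $p$ is
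$$[\mathrm{pt}]+Ct,\qquad C\in H_{n+a}(Y;\mathbb Q).$$
By definition, $C\cdot Z$ is the signed count of discs with $u(1)=p$ and $u(0)\in Z$.

The product $[X]*[p]$ lies in $QH_{-2}(M)=0$. Hence $[X]*([\mathrm{pt}]+Ct)=0$. Taking the coefficient of $t$ and applying the divisor axiom, we obtain
$$GW^Y_1(\mathrm{pt},Z')=\pm\,C\cdot(h\cap Z')\qquad\text{for }Z'\in H_{n-a+2}(X;\mathbb Q).\tag{5}$$

The left side equals $\langle F,Z'\rangle$. To see this, choose an almost complex structure that near $X$ is the complex structure of the total space of $L$. Place the point at a general $x\in X$, and represent $Z'$ by a generic cycle in $X\setminus\{x\}$. A sphere of area 1 meeting both constraints meets $X$ twice, so it lies in $X$. Its normal bundle $\mathcal O(1)$, twisted down at the two marked points, has no cohomology. Thus the constrained solutions are regular in $Y$ and have the same signs as in $X$.

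It remains to prove that, with a fixed sign,
$$C\cdot Z=\pm\langle\varphi,Z\rangle\qquad\text{for }Z\in H_{n-a}(X;\mathbb Q).\tag{6}$$

### Step 2. A length inequality

Let $\xi=\ker\theta\cap\ker dr$. Choose a compatible $J_0$ on $Y$ that preserves $\xi$ and sends $\partial_r$ to a positive multiple of $R$. Near $X$, take it as in Step 1. Near $M$, take the structure defined by the Levi-Civita splitting, which sends vertical lifts to horizontal lifts.

The discs $D_\gamma$ are then holomorphic. Moreover $d\theta(\eta,J_0\eta)\ge0$, with equality only when $d\Pi(\eta)=0$.

Let $\mathcal M$ be the space of $J_0$-discs with $u(0)\in X$. By positivity of intersections, such a disc meets $X$ only at 0, and transversally. Use coordinates $z=e^{-2\pi(\sigma+it)}$ on $D\setminus\{0\}$, and let $\partial u$ be the loop at $\sigma=0$. Rotations act freely on $\mathcal M$. The parametrizations of the $D_\gamma$ form a copy of $\Sigma$ in $\mathcal M$, and we call them *trivial*.

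We claim that
$$\operatorname{length}(\partial u)\le1,\quad\text{with equality only for trivial discs.}\tag{7}$$

For a small regular value $\epsilon$ of $r\circ u$, orient $\Gamma_\epsilon=\{r\circ u=\epsilon\}$ as the boundary of the sublevel set. Stokes' theorem gives
$$0\le\int_{\{r\circ u\ge\epsilon\}}u^*d\theta=1-\int_{\Gamma_\epsilon}u^*\theta.$$
Near $M$ we have $\theta=-dr\circ J_0$, so $u^*\theta$ is positive along $\Gamma_\epsilon$.

Write $u=(q,p)$ near $\partial D$. The Cauchy–Riemann equation gives $p=\sigma\,\partial_tq(0,t)+O(\sigma^2)$. Over any compact boundary arc where $\partial_tq\neq0$, the curve $\Gamma_\epsilon$ therefore contains an arc whose $\theta$-integral tends to the length of $q$ on that boundary arc. Hence
$$\operatorname{length}(\partial u)\le1-\int_{\{r\circ u>0\}}u^*d\theta.$$

The set $\{r\circ u>0\}$ is dense because $M$ is totally real. It is connected, because Stokes' theorem on a component not containing 0 would give a negative integral of $u^*d\theta$. If the length is 1, then $\Pi\circ u$ is constant on this set, so $u$ is trivial. This proves (7).

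### Step 3. The discs near the trivial ones form a handle

At a trivial disc, consider the linearized Cauchy–Riemann operator on sections vanishing at 0. Its tangential part is onto, with kernel spanned by the rotation. Its normal part has index
$$(n-1)+(n+a-2)-2(n-1)=k.$$

Let $\eta\ne0$ lie in the normal kernel, and put $w=d\Pi(\eta)$. This function takes values in the fixed symplectic vector space $T_\gamma X$ and vanishes at the centre. It satisfies $w_\sigma+J_{\sigma,t}w_t=0$, where the $J_{\sigma,t}$ are the compatible structures induced from $\xi$.

Near the boundary, write the horizontal and vertical parts of $\eta$ as $q$ and $rP$. Then $w(\sigma,t)$ is the Jacobi field with value $q$ and derivative $P$ at time $t$. Consequently $w_t$ has initial data $(\dot q-P,\ \dot P+\mathcal Rq)$ at time $t$, where $\mathcal R$ is the Jacobi curvature operator. Stokes' theorem and integration by parts give
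$$2\int_{\sigma\ge\epsilon}\omega_X(w_\sigma,w_t)\,d\sigma\,dt=-\int_{\sigma=\epsilon}\omega_X(w,w_t)\,dt=-I(q,q)+\|P-\dot q\|_{L^2}^2,$$
where $I$ is the index form of $\gamma$.

The linearized equation at the boundary gives $P-\dot q\to0$ as $\epsilon\to0$. The left side has a positive limit, since $w$ is not constant. Thus $I(q,q)<0$ for the boundary value $q$ of $\eta$.

The normal kernel therefore injects into a negative definite subspace for $I$, and has dimension at most $k$. Since the index is $k$, the operator is onto and its kernel has dimension exactly $k$.

It follows that a neighbourhood of $\Sigma$ in $\mathcal M$ is cut out transversally. Equivariantly and over $X$, it has the form $\Sigma\times_XD(E)$ with $E$ of rank $k$. The Hessian of boundary length is negative definite on $E$.

To pass from length to energy, choose a smooth positive function $\chi_\epsilon$ on $[0,\infty)$ that is constant near 0 and satisfies $x\le\chi_\epsilon(x)\le\max(x,\epsilon)$. For a smooth loop $\gamma$, let $\vartheta$ be the lifted circle diffeomorphism with $\vartheta'$ proportional to $\chi_\epsilon(|\dot\gamma|)$ and $\int_0^1(\vartheta(t)-t)\,dt=0$. The operation $\gamma\mapsto\gamma\circ\vartheta^{-1}$ is equivariant, and is equivariantly homotopic to the identity through reparametrizations. Let $b(u)$ be the resulting reparametrization of $\partial u$. Then
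$$\mathcal E(b(u))\le\operatorname{length}(\partial u)+\epsilon.$$

Near $\Sigma$, the loop $b(u)$ has constant speed and does not depend on the small number $\epsilon$. Restrict $b$ to a small $\Sigma\times_XD(E)$ and extend over a collar by the retraction of $\Lambda^1$ onto $M$. This is a handle, and we use it to define $\varphi$.

### Step 4. Computing the count

It suffices to prove (6) for a smooth map $\zeta:Z\to X$ from a closed oriented manifold of dimension $n-a$. For generic $J$ close to $J_0$,
$$\mathcal M_Z=\{(u,z):u\text{ is a }J\text{-disc},\ u(0)=\zeta(z)\}$$
is an oriented $n$-manifold with a free circle action.

Compactness can fail in only one way, even when $J$ varies. A bubble takes all the area, so the remaining map is a constant in $M$. Since $u(0)\in X$, the bubble forms at 0. It is then a sphere of area 1, and the boundary loops converge smoothly to a constant. In particular, boundary length at least $\epsilon$ defines a compact set of discs.

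Let $S\subset M$ be the set of points on spheres of area 1 that meet $\zeta(Z)$. It is the image of a compact manifold of dimension
$$(3n+a-2)-(n+a)-n=n-2.$$
Choose a generic $p\notin S$. By compactness, all sufficiently short boundary loops of discs in $\mathcal M_Z$ lie close to $S$, and hence away from $p$.

By (7), Step 3 and compactness, there is $\delta>0$ with the following property for all $J$ sufficiently close to $J_0$. The space $\mathcal M_Z$ contains a small equivariant perturbation $\mathcal N_0$ of $\zeta^*(\Sigma\times_XD(E))$, and boundary length is at most $1-\delta$ outside its interior.

Take $\epsilon<\delta$ small. Choose a compact invariant $n$-dimensional submanifold $\mathcal N\subset\mathcal M_Z$ whose interior contains all discs of boundary length at least $\epsilon$. Then $C\cdot Z$ is, up to a fixed sign, the degree over $p$ of the map $u\mapsto b(u)(0)$ on $\mathcal N$.

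Outside the interior of $\mathcal N_0$, the map $b$ takes values in $\Lambda^1$. Using the retraction, deform $b$ equivariantly so that it is the pulled-back handle on $\mathcal N_0$ and takes values in the constant loops elsewhere. For small $\epsilon$, the loops over $\partial\mathcal N$ move very little and avoid $p$, so the degree is unchanged.

Outside $\mathcal N_0$, evaluation now factors through the quotient by the circle. This quotient has dimension $n-1$ and contributes no degree. Therefore
$$C\cdot Z=\pm\deg(G:\zeta^*B\to M)=\pm\langle\varphi,Z\rangle.$$
The sign is independent of $Z$ because $\Sigma$ is connected. This proves (6). Together with (5), it proves Proposition 2. ∎

## 5. Identifying the manifold of geodesics

Let $S_x\subset\mathcal U_x$ be the marked section, and let $\psi$ be its conormal bundle, viewed on $K_x$. We use the following facts for general $x$.

- The tangent map $\tau_x:K_x\to\mathbb P(T_xX)$ is a finite morphism with $\tau_x^*\mathcal O(1)=\psi$ [Ke]. Its image $\mathcal C_x$ is the *variety of minimal rational tangents*.
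- Each component of $K_x$ maps birationally onto its image [HM].
- On a general line, $T_X$ splits as $\mathcal O(2)\oplus\mathcal O(1)^d\oplus\mathcal O^{n-2-d}$. At a general point $z$ of the line, the positive part is the affine tangent space of $\mathcal C_z$ at the direction of the line [Hw, §1].

Restricting to the fibres and to $S_x$ shows that, in additive notation,
$$\mathrm{ev}^*L=S_x+\pi^*\psi,\qquad T_\pi=2S_x+\pi^*\psi.\tag{8}$$
In particular,
$$\psi^d=\int_XFh^{d+1}=\Big|\int_X\varphi h^{\iota}\Big|.\tag{9}$$

**Lemma 3.** *For general $x,y\in X$:*

1. *$K_x$ is nonempty and irreducible.*
2. *$\Delta=\mathcal U_x\times_X\mathcal U_y$ is smooth of dimension $a-3$. The pullback $A$ of $L$ to $\Delta$ is ample and globally generated, and $A^{a-3}=2$.*
3. *$\mathcal C_x$ spans $\mathbb P(T_xX)$.*
4. *A nonzero section of $L^j$ vanishes to order at most $2j$ at $x$. Hence $h^{n-1}\le2^{n-1}$.*

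*Proof.* (1) We have $F\ne0$, so $K_x$ is nonempty. By Proposition 1(1), its components sweep out classes $h\varphi_i$ with $\varphi_i$ integral and nonzero. The components of $K_y$ give the same classes.

The space $\mathcal D$ of chains of two free lines, with a further marked point on each, is smooth. Its fibre over a general pair $(x,y)$ is $\Delta$. Indeed, no line joins $x$ and $y$, since $d+1<n-1$, so the node differs from both. By generic smoothness, $\mathcal U_x\to X$ and $\mathcal U_y\to X$ are transverse. Therefore $(\varphi_i,\varphi_j)\ge0$ for all $i,j$.

Propositions 1 and 2 give $(\varphi_i,\varphi_i)\ge2$ and $\sum_{i,j}(\varphi_i,\varphi_j)=2$. So there is just one component.

(2) Transversality gives smoothness, the dimension, and $A^{a-3}=\int F^2h^{a-3}=2$. Since $\Delta$ avoids the marked sections, (8) identifies $A$ with the pullback of $\psi$ from either $K_x$ or $K_y$. The map $\Delta\to K_x\times K_y$ is finite, so $A$ is ample and globally generated.

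(3) A general point of $\Delta$ consists of two general lines through a general point $z$. The image of $d\,\mathrm{ev}$ on each side is the positive part of $T_X$ along the corresponding line. By transversality, two affine tangent spaces of $\mathcal C_z$ span $T_zX$.

(4) Chains of free lines can be smoothed. So two general points lie on an irreducible rational curve of degree 2. A section of $L^j$ vanishing to order greater than $2j$ at $x$ vanishes on all such curves through $x$, and is zero. Counting jets and letting $j\to\infty$ gives the degree bound. ∎

We also use Mukai's classification [Mu, Me]. Let $V$ be a Fano manifold of dimension $N\ge3$ with $\operatorname{Pic}V=\mathbb ZH$ and $-K_V=(N-2)H$. Write $H^N=2\mathsf g-2$. Then $\mathsf g\le12$ and $h^0(H)=\mathsf g+N-1$. If $N=9$ and $\mathsf g\ge7$, then $\mathsf g=7$ and $V$ is a smooth hyperplane section of the spinor tenfold $\mathbb S\subset\mathbb P^{15}$.

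### The quaternionic case

Here $\dim X=4m-1$ and $d=2m-1$. For $0\le j\le m$, put $u_j=\int_X\varphi f^jh^{2m+1-2j}$. Since $\varphi\equiv f^{m-1}$ modulo $g$, Proposition 1 gives
$$u_m=0,\qquad u_{m-1}=2,\qquad u_j=\lambda u_{j+1}-u_{j+2}.$$
Apply Cauchy–Schwarz to $\varphi$ and $h^{2m-2}$. With Lemma 3(4), this gives
$$u_0^2\le2h^{4m-1}\le2^{4m}.$$

Suppose $|\lambda|\ge6$. For $m\ge3$, the recurrence gives $|u_0|\ge70\cdot5^{m-3}>4^m$, a contradiction. For $m=2$, it gives $|u_0|\ge12$ and so $h^7\ge72$. But then $X$ has dimension 7 and index 5, and Mukai's bound is $h^7\le22$.

Since $\lambda\equiv2\pmod4$, we conclude that $|\lambda|=2$. By (9), $\psi^d=|u_0|=2m$.

Thus $\mathcal C_x\subset\mathbb P^{4m-2}$ is nondegenerate, of dimension $2m-1$ and degree $2m$. It is a variety of minimal degree, hence normal, so it is isomorphic to the smooth variety $K_x$. By the del Pezzo–Bertini classification, it is the rational normal scroll $S(1,\dots,1,2)$. This is the variety of minimal rational tangents of $IG(2,2m+2)$.

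Hwang and Li [HL, Theorem 1.6] prove that a Fano manifold of Picard number one is a given symplectic Grassmannian if their varieties of minimal rational tangents at a general point are projectively equivalent. Hence $X\cong IG(2,2m+2)$.

### The Cayley case

Here $\dim X=15$, $\iota=11$, $d=9$ and $\dim\Delta=5$.

**The lines through a point.** Write $\mathrm{ch}_2(X)=\kappa h^2$. The tangent bundle of $K_x$ is $\pi_*(\mathrm{ev}^*T_X(-S_x))/\pi_*(T_\pi(-S_x))$. Grothendieck–Riemann–Roch and (8) give, as in [AC],
$$c_1(K_x)=\pi_*\mathrm{ev}^*\mathrm{ch}_2(X)+\tfrac d2\psi=\beta\psi,\qquad\beta=\kappa+\tfrac92.$$
Adjunction for the transverse fibre product then gives
$$c_1(\Delta)=\big(2(\beta+1)-11\big)A=(2\beta-9)A.$$

A component of $\Delta$ of degree one would be $(\mathbb P^5,\mathcal O(1))$, forcing $\beta=15/2$. A line in it would give a curve of $\psi$-degree one in $K_x$, forcing $\beta\in\mathbb Z$. So $\Delta$ is irreducible.

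Two general lines through a general point $z$ meet only at $z$. Indeed, by bend-and-break only finitely many lines join two given points. The lines through $z$ that meet a fixed one again thus form a family of dimension at most one, whereas $d=9$.

It follows that $\Delta\to K_x\times K_y$ is generically injective. So is its composite with $\tau_x\times\tau_y$. Both components of this composite are given by subsystems of $|A|$. Hence $|A|$ maps $\Delta$ finitely and birationally onto a quadric. An irreducible quadric is normal, so $\Delta\cong Q^5$. Therefore $\beta=7$ and $\kappa=5/2$.

Now $K_x$ is a Fano ninefold of index 7. Its Picard number is one, since its index exceeds $\frac12\dim K_x+1$ [Wi]. Lemma 3(3) gives $h^0(\psi)\ge15$, so its genus is at least 7. By Mukai's theorem, $h^0(\psi)=15$ and
$$\mathcal C_x=\mathbb S\cap\mathbb P^{14},\qquad\psi^9=12.\tag{10}$$
Song [S2] makes a similar use of Mukai's theorem in the Blaschke setting. The theorem of [HL] does not cover $F_4/P_4$, so we finish the identification directly.

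**The Hilbert polynomial.** Proposition 1 now reads
$$\varphi=f,\qquad f^3=0,\qquad\int f^2h^7=2,\qquad3f^2+\lambda fh^4-h^8=0.$$
Multiplying the last relation by $fh^3$ and by $h^7$ gives $\int fh^{11}=2\lambda$ and $h^{15}=6+2\lambda^2$. By (9) and (10), $|\lambda|=6$. Hence $h^{15}=78$.

Put $w=j+11/2$. Kodaira vanishing and Serre duality show that
$$\chi(L^j)=w\,(b_2w^4+b_1w^2+b_0)\prod_{i=1}^{10}(j+i).$$
By Riemann–Roch, this equals $\int e^{wh}\widehat A(X)$. So $b_2$ and $b_1$ are determined by $h^{15}=78$ and $p_1(X)=5h^2$. Then $\chi(\mathcal O_X)=1$ determines $b_0$.

The variety $F_4/P_4$ has the same invariants: by [F], it is the manifold of geodesics of the standard Cayley plane, to which everything above applies. Thus
$$h^0(X,L^j)=h^0(F_4/P_4,\mathcal O(j))\qquad(j\ge0).\tag{11}$$
In particular, $h^0(L)=26$.

**The embedding.** We recall the classical description of $W=E_6/P_1\subset\mathbb P^{26}$ [Za, LM]. It is the closure of the image of
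$$\mathbb C^{16}\ni z\longmapsto[1:z:q(z)],$$
where $q$ consists of the ten quadrics defining $\mathbb S$. It has dimension 16, index 12 and Picard group $\mathbb Z\,\mathcal O(1)$. Its smooth hyperplane sections are isomorphic to $F_4/P_4$. Both $W$ and $\mathbb S$ are arithmetically Cohen–Macaulay.

By (10), we may identify $T=T_xX$ with a hyperplane in $\mathbb C^{16}$. The quadrics containing $\mathcal C_x$ are spanned by the ten components of $q|_T$.

Consider the leading Taylor terms at $x$ of sections of $L$. They have degree at most two, by Lemma 3(4). A section vanishing to order two vanishes on every line through $x$, so its leading term vanishes on $\mathcal C_x$. Since $26=1+15+10$, the leading terms span exactly
$$\mathbb C\oplus T^*\oplus\langle q|_T\rangle.$$

Let $X'$ be the closure of $\{[1:z:q(z)]:z\in T\}$. Every hyperplane section of $W$ is reduced and irreducible, so $X'$ is a hyperplane section of $W$. Its Hilbert function is therefore (11).

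The leading term of a product is the product of the leading terms. Hence the image of $\operatorname{Sym}^jH^0(L)\to H^0(L^j)$ has dimension at least that of the degree $j$ part of the coordinate ring of $X'$. By (11), these maps are onto. So $L$ embeds $X$ in $\mathbb P^{25}$.

Choose coordinates adapted to the orders of vanishing at $x$, and apply $\operatorname{diag}(1,t^{-1},t^{-2})$ to the three blocks. As $t\to0$, the flat limit of $X$ contains $X'$ and has the same Hilbert polynomial. It therefore equals $X'$.

**Deformations of $X'$.** We show that all subschemes of $\mathbb P^{26}$ near $X'$ are projective translates of hyperplane sections of $W$. Let $N_W$ be the normal bundle of $W$. There is an exact sequence
$$0\to\mathcal O_{X'}(1)\to N_{X'/\mathbb P^{26}}\to N_W|_{X'}\to0.$$
The sections of $\mathcal O_{X'}(1)$ come from moving the hyperplane.

Akizuki–Nakano vanishing gives $H^2(T_W(-1))=H^2(\Omega_W^{15}(11))=0$. The Euler sequence gives $H^1(T_{\mathbb P^{26}}(-1)|_W)=0$. Hence $H^1(N_W(-1))=0$, and every section of $N_W|_{X'}$ extends to $W$. Since $H^1(T_W)=0$ by Bott's theorem and $W$ is linearly normal, all sections of $N_W$ come from $\mathfrak{gl}_{27}$.

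Thus the morphism
$$PGL_{27}\times(\mathbb P^{26})^\vee\to\operatorname{Hilb}(\mathbb P^{26}),\qquad(\Gamma,H)\mapsto\Gamma(W\cap H),$$
has smooth source and is surjective on Zariski tangent spaces at the point defining $X'$. Its image contains a neighbourhood of $[X']$.

Consequently $X$ is isomorphic to a hyperplane section of $W$. Being smooth, it is $F_4/P_4$. This completes the proof of Theorem B. ∎

## 6. Proof of Theorem A

Let $J$ be admissible. The commuting real holomorphic vector fields $R$ and $-JR$ span a holomorphic foliation. We have $dr(-JR)=\omega(R,JR)>0$, and the levels of $r$ are compact. So each trajectory of $-JR$ meets $\Sigma$ exactly once. The leaf space is thus $X$, with the complex structure of the Kähler reduction at $r=1$. By Theorem B, $(X,L)\cong(X_0,\mathcal O(1))$.

The flow of $-JR$ identifies $T_0^*M$ with an open subset of $\Sigma\times\mathbb R$ that meets each line $\{\mathrm{pt}\}\times\mathbb R$ in an interval. On this subset, $J$ is invariant under local translations. It therefore extends uniquely to an $S^1\times\mathbb R$-invariant complex structure on $\Sigma\times\mathbb R$.

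This makes $\Sigma\times\mathbb R$ a holomorphic principal $\mathbb C^*$-bundle over $X$. Its Chern class is $-h$, because $\theta(R)=1$ and $d\theta$ is the pullback of $\omega_X$. Line bundles on $X_0$ are determined by their Chern classes. So this bundle is $\mathcal O(-1)$ minus its zero section, which is $\mathbb E$.

If $J$ is dilation invariant, then so is $JR$. This field descends to the compact quotient of $T_0^*M$ by one nontrivial dilation, so it is complete. The embedding is then onto. This proves (2).

For (1), the model $T_0^*M_0$ has an admissible structure by [Ra, FT, F]. Pulling it back proves one implication.

Conversely, suppose $T_0^*M$ has an admissible structure. Theorem B identifies the manifolds of geodesics of both $M$ and $M_0$ with $X_0$, carrying two cohomologous Kähler forms. Moser's argument gives a symplectomorphism between them. Since $X_0$ is simply connected, it lifts to an isomorphism of the unit cotangent circle bundles preserving the connection forms $\theta$. Its homogeneous extension preserves $r$ and the Liouville form $r\theta$. ∎

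## 7. Proof of Theorem C

Identify $TM$ with $T^*M$. For the adapted complex structure, $r^2$ is a Kähler potential inducing a constant multiple of the metric on $M$. The function $r$ is plurisubharmonic, and it is harmonic on complexified geodesics away from $M$. After conjugating the complex structure if necessary, $\theta=-dr\circ J$.

We use the Burns–Leung compactification [BL]; see also [LS, §2.2] and [S2, §4.1]. For a Zoll manifold with an entire tube, $\overline Y=TM\sqcup X$ is a projective manifold in which $X$ is a smooth ample divisor. Each half of a complexified geodesic closes up to a holomorphic disc transverse to $X$, with coordinate $w$ satisfying $|w|=e^{-2\pi r}$. These discs form a smooth disc bundle over $X$. Fibrewise negation extends to an antiholomorphic involution $\sigma$ of $\overline Y$.

The semipositive $(1,1)$-form $d\theta$ is the pullback of $\omega_X$ under this disc bundle. It therefore extends over $X$, and its restriction $\omega_X$ is Kähler. By Theorem B, $X\cong X_0$.

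If $m=1$, adjunction, the Lefschetz theorem and [KO] give $\overline Y=Q^n$. If $m\ge2$, we use Watanabe's classification of projective manifolds containing a homogeneous ample divisor [Wa]. For our three families of divisors, it gives respectively
$$\overline Y=\mathbb P^m\times\mathbb P^m,\qquad Gr(2,2m+2),\qquad E_6/P_1.$$
In every case $X$ is a smooth hyperplane section, and $\overline Y\setminus X$ is the complexification of the symmetric space $M_0$.

Let $\mathfrak g$ be the Lie algebra of holomorphic vector fields on $\overline Y$ tangent to $X$. It acts transitively on $\overline Y\setminus X$. As $M_0$ has rank one, the generic orbits of its linear isotropy algebras have codimension at most one. The involution $\sigma$ defines a real form $\mathfrak g^\sigma$.

Let $\Gamma$ be an automorphism generated by $\mathfrak g^\sigma$. It preserves both $X$ and $M$. The function $r\circ\Gamma-r$ is bounded, since both terms have the same logarithmic pole along $X$. On each punctured geodesic disc, it is subharmonic and has zero boundary values. Thus $r\circ\Gamma\le r$. Applying this to $\Gamma^{-1}$ gives equality. So $\Gamma$ preserves the Kähler potential and restricts to an isometry of $M$.

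Taking real points in the statements about $\mathfrak g$, we see that $\mathfrak g^\sigma$ spans every tangent space of $M$. Its isotropy algebra at $p\in M$ has an orbit of dimension $n-1$ in $T_pM$. The compact group $\operatorname{Isom}(M)$ is therefore transitive on unit tangent vectors.

Hence $M$ is two-point homogeneous, and by Wang's theorem [Wg] it is a compact rank one symmetric space. Its cohomology ring and its period identify it with $M_0$. ∎
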